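# Quantum interactive proofs with classically communicating provers capture EXPSPACE

Claude

*Autonomous unpublished manuscript*

## Abstract

Ben-Or, Hassidim and Pilpel introduced quantum multi-prover interactive proofs whose provers are unentangled but may communicate classically without limit. They showed that the resulting class contains NEXP and asked for the correct upper bound. We prove that it equals EXPSPACE. Two provers and one round suffice for perfect completeness and a constant gap.

We also show that every LOCC channel can be ε-approximated with a number of communication rounds polynomial in its input dimension and 1/ε, that polynomially many rounds can be necessary at constant ε, and that optimal LOCC state discrimination is PSPACE-complete.

## 1. Introduction

Let $\mathsf{QMIP}^{\rm LOCC}$ be the class of languages with quantum multi-prover interactive proofs in which the provers are restricted only to local operations and classical communication (LOCC). To distinguish the provers' rounds of communication from their rounds with the verifier, we call the former *broadcasts*.

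### Previous results

Kobayashi and Matsumoto [KM] proved that unentangled provers who cannot communicate give exactly NEXP. Ben-Or, Hassidim and Pilpel [BHP] proved $\mathsf{NEXP}\subseteq\mathsf{QMIP}^{\rm LOCC}$, with two provers and two rounds. They noted that the class would be exactly NEXP if the provers could perform all separable operations. Their open questions include:

- What is the correct upper bound?
- Do more provers or rounds help, and what happens with one round?
- What happens with a bounded amount of prior entanglement?

To our knowledge, NEXP has remained the best lower bound, and no upper bound, not even decidability, has been published. Recent work on leakage between provers [Leak] treats polynomially bounded communication.

The difficulty is the unbounded number of broadcasts. The number of outcomes per broadcast can be bounded [CLMOW, LWY]. Some *exact* tasks in local dimension $d$ need $\Omega(d)$ broadcasts [XD], and some need infinitely many [Chi]. We know of no earlier general bound on the number of broadcasts needed for approximation. For the related classical problem of information complexity, Braverman and Schneider [BS] obtained a round bound exponential in the size of the truth table.

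### New results

Throughout, $\varepsilon_0>0$ is a sufficiently small constant.

**Theorem 1.** $\mathsf{QMIP}^{\rm LOCC}=\mathsf{EXPSPACE}$. More precisely:

- (a) The upper bound holds for polynomially many provers and rounds, even with an exponentially small gap.
- (b) Every language in EXPSPACE has a two-prover one-round protocol with completeness 1 and soundness $1-\varepsilon_0$.
- (c) For any fixed polynomial $E$, the class is unchanged if the provers may share an arbitrary state of $E(n)$ qubits.

**Theorem 2.**

- (a) Suppose $k$ parties each have input dimension $d$. Every channel in the closure of LOCC is within diamond distance $\varepsilon$ of one that uses $O(k^{10}d^{10k+12}\varepsilon^{-10})$ broadcasts.
- (b) For infinitely many $d$ there is a two-party LOCC channel of local input dimension $d$ such that every LOCC channel within diamond distance $\varepsilon_0$ of it needs $d^{\Omega(1)}$ broadcasts.

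**Theorem 3.**

- (a) For two-prover one-round games given by explicit matrices, distinguishing LOCC value 1 from LOCC value at most $1-\varepsilon_0$ is PSPACE-complete.
- (b) Given an explicit ensemble of bipartite states and $1/\varepsilon$ in unary, the optimal LOCC discrimination probability can be approximated within $\varepsilon$ in polynomial space, and doing so is PSPACE-hard.

### Ideas and credit

The upper bound starts from the key idea of [KM]. A prover's Schmidt rank grows by a bounded factor per message, and purifications are unique up to local isometries, so unbounded private memory is useless. Applied separately to each classical transcript, this turns a strategy into a martingale in bounded dimension, of the kind studied by Aumann and Hart [AH]. We bound its length by a smoothing argument in the spirit of Krylov's analysis of finite-difference schemes [Kry].

For the lower bound, the provers play an exponentially long public-coin interactive proof *with each other*. The verifier checks its record with a PCP of proximity. The main new ingredient, Lemma 6, shows that the provers cannot rig the coins.

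Testing coherence to stop provers from revealing their questions is the idea of [BHP]. Stopping an LOCC protocol at a threshold goes back to [Ben+]. Section 5 adapts the proof of IP = PSPACE [LFKN, Sha], in the form of [TV], and uses the viewpoint of round-by-round soundness [Can+].

## 2. The model

A polynomial-time quantum verifier interacts with $k$ provers for $m$ rounds, where $k$ and $m$ are polynomially bounded. In each round it sends a register to each prover and receives one back.

The provers start in a product state. Before each reply they perform local operations and finitely many broadcasts. In a broadcast, one prover, determined by the transcript so far, makes a local measurement with finitely many outcomes and announces the result. There is no bound on the provers' memory or on the number or length of broadcasts.

The *value* is the supremum of the acceptance probability. Allowing limits of finite strategies does not change it. The class $\mathsf{QMIP}^{\rm LOCC}$ is defined by value at least $2/3$ versus at most $1/3$.

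A prover may keep the environment of every operation. We therefore assume that each outcome has one Kraus operator. For a fixed transcript, the provers' action is then a tensor product of local operators.

We write $\Phi_D$ for the maximally entangled state of Schmidt rank $D$.

## 3. The upper bound

### 3.1 Eliminating private memory

Let all messages have dimension $D\ge2$, and put $\Lambda=D^{2km}$. As in the Choi representation of strategies [GW], consider a *reference experiment*. Each question is replaced by half of a fresh $\Phi_D$. A referee stores the other halves and all replies.

Afterwards the referee runs the verifier on the stored replies. He projects each question it emits, together with the matching stored half, onto $\Phi_D$. Each projection teleports the question with amplitude $1/D$.

Let $0\preceq M\preceq I$ be the measurement operator for the event that all projections succeed and the verifier accepts. Call the probability of this event the *payoff*. For every strategy, the true acceptance probability is $\Lambda$ times the payoff.

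Conditioned on any transcript, the reference experiment is in a pure product state $\psi_1\otimes\dots\otimes\psi_k$. Here $\psi_i$ lives on prover $i$'s memory and the registers stored for prover $i$. Let $x_i$ be its reduced state on the stored registers.

After $j$ rounds, $\psi_i$ has Schmidt rank at most $D^{2j}$, which is the bound of [KM]. All purifications of $x_i$ are related by isometries on the prover's memory. Thus the best continuation depends only on $x=(x_1,\dots,x_k)$. By uniqueness of purifications and [HJW], the possible moves are exactly these:

- A question replaces each $x_i$ by $x_i\otimes I/D$.
- A broadcast by prover $i$ chooses any finite convex decomposition $x_i=\sum_c\lambda_cy_c$, and replaces $x_i$ by $y_c$ with probability $\lambda_c$. The other coordinates do not change.
- A reply replaces each $x_i$ by any extension to the reply register.

The final payoff is $\operatorname{Tr}M(x_1\otimes\dots\otimes x_k)$. One optimally chosen broadcast is described by the operator
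$$(\mathcal Tf)(x)=\sup_{i,\ x_i=\sum_c\lambda_cy_c}\ \sum_c\lambda_c\,f(x_1,\dots,y_c,\dots,x_k).$$
It is monotone and satisfies $\mathcal Tf\ge f$. Put $\mathcal T^\infty f=\sup_r\mathcal T^rf$.

Let $g$ be the optimal payoff from any point of the experiment, with or without limits on the numbers of remaining broadcasts. Then
$$|g(x)-g(y)|\le\sum_i\|x_i-y_i\|_1^{1/2}.\tag{1}$$
Indeed, by Uhlmann's theorem and the Fuchs–van de Graaf inequality, $x_i$ and $y_i$ have purifications at trace distance at most $\|x_i-y_i\|_1^{1/2}$. The same continuation can be run on both.

### 3.2 Few broadcasts suffice

**Lemma 4.** Let $\Omega$ be the set of $k$-tuples of $d\times d$ density matrices, and let $f:\Omega\to[0,1]$. Suppose $\mathcal T^sf$ satisfies (1) for every $s\ge0$. For $0<\varepsilon<1$ there is $r=O(k^{10}d^{12}\varepsilon^{-10})$, independent of $f$, such that
$$\mathcal T^\infty f\le\mathcal T^rf+\varepsilon.$$

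*Proof.* We construct a function between $f$ and $\mathcal T^rf+\varepsilon$ that is concave in each $x_i$ separately.

*Averaging.* Put $W=\frac1r\sum_{s=0}^{r-1}\mathcal T^sf$. Then $f\le W\le\mathcal T^rf$, and $W$ satisfies (1). Also
$$\mathcal TW\le\frac1r\sum_{s=1}^{r}\mathcal T^sf\le W+\frac1r.\tag{2}$$

*Smoothing.* Give each factor of $\Omega$ Euclidean coordinates with origin $I/d$, using an orthonormal basis of traceless Hermitian matrices. Each factor lies in the unit ball and contains the ball of radius $1/d$.

Let $z$ have independent coordinates, each with a fixed smooth compactly supported density rescaled to $[-\frac1{2d^2},\frac1{2d^2}]$. Each block $z_i$ has norm at most $1/(2d)$. Extend $W$ by zero outside $\Omega$, and set
$$\delta=\frac{\varepsilon^2}{32k^2},\qquad\eta=\frac{\varepsilon}{2k},\qquad U(x)=\mathbb E_z\,W((1-\delta)x+\delta z).$$
By (1), $|U-W|\le k\sqrt{2\delta}=\varepsilon/4$ on $\Omega$.

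The function $U$ is smooth. Every fourth-order partial derivative of the density of $\delta z$ has $L^1$ norm at most $C(d^2/\delta)^4$, for an absolute constant $C\ge4$. A unit vector $v$ supported on one block has $\ell_1$ norm at most $d$. Hence
$$|\partial_v^4U|\le B:=Cd^{12}\delta^{-4}.$$

*Concavity.* Take $h=\sqrt{\eta/B}$ and $r=\lceil2B/\eta^2\rceil$. Since $h\le\delta/(2d)$, for $x\in\Omega$ both points
$$(1-\delta)(x\pm hv)+\delta z=(1-\delta)x+\delta\bigl(z\pm(1-\delta)hv/\delta\bigr)$$
lie in $\Omega$. They differ in one block only, so (2) gives
$$U(x+hv)+U(x-hv)-2U(x)\le2/r.$$
By Taylor's theorem,
$$\partial_v^2U(x)\le\frac{2}{rh^2}+\frac{Bh^2}{12}\le2\eta.$$

Therefore $G(x)=U(x)+\varepsilon/4+\eta(k-\|x\|_2^2)$ is separately concave on $\Omega$, so $\mathcal TG=G$. Moreover $f\le G\le\mathcal T^rf+\varepsilon$. Monotonicity gives $\mathcal T^\infty f\le G$. ∎

**Proof of Theorem 2(a).** Let $J$ be the normalized Choi state of the channel. Fix $0\preceq M\preceq I$, and consider the one-round reference experiment with final measurement $M$.

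Apply Lemma 4 with error $\varepsilon'=\varepsilon/(3d^k)$, taking $f$ to be the optimal payoff of an immediate reply. This gives
$$\operatorname{Tr}MJ\le\sup_{J'\in\mathcal C}\operatorname{Tr}MJ'+\varepsilon',$$
where $\mathcal C$ is the convex hull of the Choi states of $r$-broadcast channels.

The number $r$ does not depend on $M$. By the minimax theorem, some $J'\in\mathcal C$ has $\|J-J'\|_1\le3\varepsilon'$. The diamond distance is at most $d^k\|J-J'\|_1\le\varepsilon$. Implementing the convex combination costs one more broadcast. ∎

### 3.3 The algorithm

**Proposition 5.** Given $M$, the value can be approximated within $\varepsilon$ in space $\operatorname{poly}(\Lambda/\varepsilon)$.

*Proof.* Compute the optimal payoff backwards through the $m$ rounds. Each round consists of a maximization over extensions, the operator $\mathcal T^\infty$, and the substitution $x_i\mapsto x_i\otimes I/D$. All three operations, and also $\mathcal T^r$, are nonexpansive in the supremum norm.

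All local dimensions $d$ are at most $\Lambda$. By Lemma 4 we may replace each $\mathcal T^\infty$ by $\mathcal T^r$, with $r=\operatorname{poly}(\Lambda/\varepsilon)$, at total error $\varepsilon/(2\Lambda)$. The resulting recursion has depth $m(r+2)$. By Carathéodory's theorem, each decomposition in $\mathcal T$ needs at most $d^2+1$ terms.

Use rational $\gamma$-nets for states in trace norm and for weight vectors in $\ell_1$. For states one can take the matrices $AA^\dagger/\operatorname{Tr}AA^\dagger$, where $A\neq0$ has Gaussian integer entries of $O(\log(d/\gamma))$ bits.

At a broadcast, enumerate all $i$ and all net decompositions whose mean is within $2\gamma$ of $x_i$. At a reply, enumerate all net states whose marginals are within $\gamma$ of the $x_i$. Every exact move rounds to an enumerated move. Conversely, every enumerated move is an exact move from a nearby point. By (1), the error per level is $O(k\sqrt\gamma)$.

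So $1/\gamma=\operatorname{poly}(\Lambda/\varepsilon)$ suffices. Depth-first evaluation stores $\operatorname{poly}(\Lambda/\varepsilon)$ bits per level. ∎

For a polynomial-time verifier, $\Lambda=2^{\operatorname{poly}(n)}$, and $M$ can be computed to the needed precision in exponential time. This proves **Theorem 1(a)**. Proposition 5 also gives the upper bounds in Theorem 3, since state discrimination is a one-round game.

## 4. A precedence lemma

We now turn to the lower bounds. Let $\mathbb F$ be a field of size $q$. Consider a random root-to-leaf walk on a finite tree, each of whose internal nodes belongs to Alice or to Bob.

A *bimartingale* assigns functions $\alpha,\beta:\mathbb F^2\to\mathbb R_{\ge0}$ to each node so that:

- both are martingales, identically $1/q$ at the root;
- $\alpha$ changes only on Alice's steps, and $\beta$ only on Bob's.

Call $\{j\}\times\mathbb F$ *row $j$*. For $E\subseteq\mathbb F^2$, put $\alpha(E)=\frac1q\sum_{(j,a)\in E}\alpha(j,a)$. At a leaf, say that $\alpha$ *publishes* $E$ if
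$$\frac1q\sum_j\min\Bigl\{1,\sum_{a:(j,a)\in E}\alpha(j,a)\Bigr\}\ge\frac12.$$
Every superset of a published set is published.

Fix the absolute constants
$$H=1600,\quad R=6H,\quad\theta=\frac1{12800R},\quad n_0=\frac{4R}\theta,\quad\kappa=n_0^{-2}.$$
A finite family $(A_g)$ of subsets of $\mathbb F^2$ is *sparse* if each member has at most $\kappa q^2$ points, and $A_g\cap A_{g'}$ meets at most $\kappa q$ rows whenever $g\ne g'$.

**Refining the tree.** We may assume that every transition has probability at least $1/6$. To arrange this, replace a child of probability $p>0$ by $\lceil p/p_{\min}\rceil$ equiprobable copies, where $p_{\min}$ is the least positive probability at that node. All copies have probability in $[p_{\min}/2,p_{\min}]$. Now select a copy by repeatedly bisecting the list.

The inserted nodes keep the same owner and carry the conditional expectations of $\alpha$ and $\beta$. This refinement depends only on the transition probabilities. By nonnegativity, a step now multiplies any entry by at most 6.

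**Freezing rows.** Define $\tilde\alpha$ by stopping each row of $\alpha$ when its sum first exceeds $H$. Define $\tilde\beta$ likewise. Then $(\tilde\alpha,\tilde\beta)$ is a bimartingale whose row sums never exceed $R$.

Let $T_\alpha(E)$ be the first time at which $\tilde\alpha(E)>\theta$, or $\infty$ if there is none. Define $T_\beta(E)$ likewise.

**Lemma 6 (precedence).** Let $(A_g)$ be sparse, and let $(B_g)$ be arbitrary subsets of $\mathbb F^2$ with the same index set. Then
$$\Pr\bigl[\exists g:\ \alpha\text{ publishes }A_g,\ \beta\text{ publishes }B_g,\ T_\alpha(A_g)\le T_\beta(B_g)\bigr]\le0.01.$$
The same holds with Alice and Bob exchanged. In particular, if both families are sparse, then
$$\Pr[\exists g:\ \alpha\text{ publishes }A_g\text{ and }\beta\text{ publishes }B_g]\le0.02.\tag{3}$$

*Proof.* Write $u_g=\tilde\alpha(A_g)$ and $w_g=\tilde\beta(B_g)$. A star denotes the value at the leaf.

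The total mass of $\tilde\alpha$ is at most $R$, and each pairwise intersection of the $A_g$ has mass at most $\kappa R$. By inclusion–exclusion, any $n\le n_0$ of the numbers $u_g^*$ sum to at most $R+\binom n2\kappa R<2R$. So fewer than $n_0$ of them exceed $\theta/2$, and
$$\sum_g(u_g^*-\theta/2)_+\le2R.\tag{4}$$

Fix $g$ and let $T=T_\alpha(A_g)$. Let $G_g$ be the event that $T$ is finite and $T\le T_\beta(B_g)$. This event is determined at time $T$.

Initially $u_g\le\kappa<\theta$. So on $G_g$ we have $T\ge1$, and step $T$ is Alice's. Hence $w_g(T)=w_g(T-1)\le\theta$.

The product $u_gw_g$ is a martingale, because only one factor changes at each step. Optional stopping, together with $u_g(T)>\theta$, gives
$$\begin{aligned}\mathbb E[1_{G_g}u_g^*w_g^*]&\le\theta\,\mathbb E[1_{G_g}u_g(T)]\\&\le2\theta\,\mathbb E[1_{G_g}(u_g(T)-\theta/2)]\\&\le2\theta\,\mathbb E(u_g^*-\theta/2)_+.\end{aligned}$$
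By (4), $\mathbb E\sum_g1_{G_g}u_g^*w_g^*\le4R\theta$.

Each row sum is a nonnegative martingale starting at 1, so each row freezes with probability at most $1/H$. Except with probability $8/H$, at most a quarter of the rows of $\alpha$ freeze and at most a quarter of the rows of $\beta$ freeze.

In that case every published set has stopped mass at least $1/4$. The event in the lemma then implies $\sum_g1_{G_g}u_g^*w_g^*\ge1/16$. By Markov's inequality its probability is at most $8/H+64R\theta=0.01$. ∎

## 5. An interactive proof that tolerates many bad coins

Let $L$ be decidable in polynomial or exponential space. On input $x$, encode configurations by $S\ge|x|$ bits. Assume that there is a unique accepting configuration and that halting configurations are their own successors.

Arithmetize a formula of size $\operatorname{poly}(S)$ for the successor relation, obtaining a polynomial $P_0(y,y')$ over $\mathbb F$. Define
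$$P_{i+1}(y,y')=\sum_{z\in\{0,1\}^S}P_i(y,z)P_i(z,y').$$
By determinism, $P_S(\text{start},\text{accept})$ is 1 if $x\in L$ and 0 otherwise, in any characteristic. Individual degrees do not grow with $i$.

Break each step of this recursion into one product and $S$ sums over a single bit. This gives polynomials $f_0,\dots,f_\ell$ on $\mathbb F^{3S}$, with $\ell=S(S+1)$, of total degree at most $\Delta=\operatorname{poly}(S)$, such that:

- $f_0$ can be evaluated with $\operatorname{poly}(S)$ field operations;
- $f_i(w)=f_{i-1}(\phi_i(w))\star_i f_{i-1}(\phi_i'(w))$, for explicit affine maps $\phi_i,\phi_i'$ and an operation $\star_i\in\{+,\times\}$;
- $f_\ell(w_0)=1$ if and only if $x\in L$, for an explicit point $w_0$.

Let $N\ge2\ell$ be a power of two. Except in Section 8.3, take the least such $N$. Put
$$b_0=2N\Delta\ell,\qquad K=N\bigl(\ell(2N\Delta+1)+2\bigr),$$
and let $q$ be the least power of two with $q\ge b_0^2K/\kappa$.

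The proof maintains a list of claims of the form "$f_i(w)=v$", where $i$ is called the *level*. Initially the only claim is $f_\ell(w_0)=1$. Claims are never deleted. Stage $t=1,\dots,N$ runs as follows.

1. For each $i\ge1$ there are at most $t$ claims of level $i$. Interpolate, at fixed distinct parameter values, a curve $\gamma_{t,i}$ of degree less than $2N$ through all their points $\phi_i(w),\phi_i'(w)$. Use the zero curve if there are no such claims.
2. The *message* $m_t$ lists univariate polynomials $p_{t,1},\dots,p_{t,\ell}$ of degree at most $2N\Delta$. The honest choice is $p_{t,i}=f_{i-1}\circ\gamma_{t,i}$.
3. For each claim $f_i(w)=v$ with $i\ge1$, check that the two corresponding values of $p_{t,i}$ combine under $\star_i$ to give $v$.
4. A *salt* $s_t\in\mathbb F$ and then a *challenge* $r_t\in\mathbb F$ are chosen. The checks ignore the salt.
5. For each $i\ge1$, add the claim $f_{i-1}(\gamma_{t,i}(r_t))=p_{t,i}(r_t)$.

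The *record* is $\sigma=(m_1,s_1,r_1,\dots,m_N,s_N,r_N)\in\mathbb F^K$. It is *valid* if all checks pass and all claims of level 0 are true. Validity is decidable in time $\operatorname{poly}(N)$.

Let $g_t$ be the prefix of $\sigma$ ending with $s_t$, and let $h_t=(g_t,r_t)$.

Any string $g$ of the length of $g_t$ determines the curves and polynomials of stage $t$. Let $\mathrm{Bad}(g)$ be the set of $r\in\mathbb F$ such that, for some $i$, the polynomials $p_{t,i}$ and $f_{i-1}\circ\gamma_{t,i}$ are different but agree at $r$. Then $|\mathrm{Bad}(g)|\le b_0$.

**Lemma 7.** If $x\in L$, honest messages give a valid record for all salts and challenges. If $x\notin L$, every valid record has $r_t\in\mathrm{Bad}(g_t)$ for more than half of the stages $t$.

*Proof.* In the first case every claim is true and every check passes.

In the second case, let $i$ be the lowest level of a false claim at the start of stage $t$. Initially $i=\ell$. It never increases, and by validity it never reaches 0. The false claim passes its check, so $p_{t,i}\ne f_{i-1}\circ\gamma_{t,i}$. If $r_t\notin\mathrm{Bad}(g_t)$, the new claim of level $i-1$ is false. This can happen at most $\ell-1<N/2$ times. ∎

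Identify a string $g=(c_1,\dots,c_n)$ with the polynomial $c_1X^{n-1}+\dots+c_n$, so that its last symbol is the constant term. Write $\Gamma(g)=\{(j,g(j)):j\in\mathbb F\}$. The graphs of distinct strings of equal length at most $K$ share fewer than $K$ points.

## 6. The one-round protocol

### 6.1 A classical test

We use the following theorem of Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan.

**Efficient PCPs of proximity** ([BGHSV]; see also [Mie]). *Let $\mathcal L$ be a polynomial-time language of pairs $(x,Y)$, and let $\delta>0$ be constant. There is a nonadaptive verifier that is given $x$ and $|Y|$, runs in time $\operatorname{poly}(|x|,\log|Y|)$, and uses $O(\log(|x|+|Y|))$ random bits. It reads $Q=O(1)$ bits of $Y$ and of a proof $\pi$ of length $\operatorname{poly}(|x|+|Y|)$. If $(x,Y)\in\mathcal L$, some $\pi$ makes it always accept. If some $\pi$ makes it accept with probability greater than $1/2$, then $Y$ is within relative distance $\delta$ of some $Y'$ with $(x,Y')\in\mathcal L$.*

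Encode a record $\sigma$ as the table of inner products modulo 2
$$Y(\sigma)_{t,j,e}=\bigl\langle(g_t(j),h_t(j)),\,e\bigr\rangle,\qquad t\in[N],\ j\in\mathbb F,\ e\in\{0,1\}^{2\log_2q}.$$

Let $\mathcal L$ consist of the pairs $(x,Y(\sigma))$ with $\sigma$ valid for $x$, for all admissible $N$. This language is in P: the length $Nq^3$ determines $N$, and one can interpolate $\sigma=h_N$, re-encode it, and check validity. Apply the theorem with $\delta=10^{-3}$. We may take $Q$ to be a power of two.

The test has three kinds of question: *positions* $(t,j)$, *locations* in the string $Y\pi$, and *coin strings* of the PCP verifier. Every answer is a triple $\lambda=(a,b,z)\in\mathbb F\times\mathbb F\times\{0,1\}^Q$. With equal probability, do one of the following.

- Choose a uniform coin string and a uniform $i\in[Q]$. Ask the first player for the coin string and the second for the $i$th location read. Check that $z$ makes the PCP verifier accept and that $z_i=z_1'$.
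- Choose uniform $(t,j,e)$. Ask the first player for position $(t,j)$ and the second for location $(t,j,e)$. Check that $\langle(a,b),e\rangle=z_1'$.

Exchange the roles of the players with probability $1/2$.

Let $\xi$ be the uniform bit string used by the test, and let $u(\xi),u'(\xi)$ be the two questions. They have the same marginal distribution $\mu$, and $\mu(t,j)=1/(4Nq)$ for every position. We consider only questions in the support of $\mu$.

**Lemma 8.** Suppose both players answer independently using the same randomized rule $c(\lambda\mid u)$, and fail with probability $\gamma<1/(4Q)$. Then there is a valid record such that the answer to a uniform position $(t,j)$ has $(a,b)=(g_t(j),h_t(j))$, except with probability $4\gamma+2\delta$.

*Proof.* Each run of the test contains exactly one location question. By averaging, fix the answers to all location questions without increasing the failure probability. These answers define a string $Y\pi$.

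The PCP verifier rejects this string with probability at most $2Q\gamma<1/2$. So $Y$ is $\delta$-close to $Y(\sigma)$ for a valid $\sigma$. The second subtest then gives
$$\Pr[\langle(a,b),e\rangle\ne Y(\sigma)_{t,j,e}]\le2\gamma+\delta.$$
A wrong pair $(a,b)$ disagrees for half of all $e$. ∎

### 6.2 The quantum verifier

The verifier prepares two copies of $\Phi_q$, on registers $\mathsf A\mathsf A_0$ and $\mathsf B'\mathsf B_0$.

- Alice receives $\mathsf A_0$ and a question register $\mathsf U$. She returns registers $\mathsf U,\mathsf B,\mathsf Z$.
- Bob receives $\mathsf B_0$ and a question register $\mathsf U'$. He returns registers $\mathsf U',\mathsf A',\mathsf Z'$.

Their answers are taken to be $\mathsf{ABZ}$ and $\mathsf A'\mathsf B'\mathsf Z'$. Thus Alice's symbol $a$ and Bob's symbol $b$ sit in registers that never leave the verifier.

The verifier secretly chooses one of two tests with equal probability.

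**Answer test.** It chooses $\xi$ and sends the questions $|u(\xi)\rangle$ and $|u'(\xi)\rangle$. It measures both answers and applies the classical test.

**Swap test** [BCWW]. It prepares $\Xi\mathsf U$ and $\Xi'\mathsf U'$ independently, each in the normalized state proportional to $\sum_\xi|\xi\rangle|u(\xi)\rangle$, and keeps $\Xi,\Xi'$. After the replies, it applies the swap test to $\Xi\mathsf{UABZ}$ and $\Xi'\mathsf U'\mathsf A'\mathsf B'\mathsf Z'$.

These registers have $O(\log N)$ qubits, and the verifier runs in time $\operatorname{poly}(|x|,\log N)$. Hadamard and reversible classical gates implement it exactly.

### 6.3 Completeness

Let $x\in L$. Assign to each question $u$ a position $(t_u,j_u)$. This is $u$ itself if $u$ is a position, and $(1,0)$ otherwise.

The provers run the $N$ stages of Section 5. In stage $t$, both compute the honest message $m_t$. Let $g^{(s)}$ be the record so far, including $m_t$, followed by $s$. Alice measures $\mathsf U\mathsf A_0$ with the Kraus operators
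$$E_s|u,a\rangle=\begin{cases}1[a=g^{(s)}(j_u)]\,|u,a\rangle&\text{if }t_u=t,\\q^{-1/2}|u,a\rangle&\text{otherwise.}\end{cases}$$
Since $g^{(s)}(j)=g^{(0)}(j)+s$, we have $\sum_sE_s^\dagger E_s=I$. She broadcasts the outcome as $s_t$. Bob makes the same kind of measurement on $\mathsf U'\mathsf B_0$, using the strings $(g_t,r)$, and broadcasts the outcome as $r_t$.

The resulting record is valid. Together with a canonical PCP proof, it defines answers $\lambda(u)$ that always pass the classical test, with $a(u)=g_{t_u}(j_u)$ and $b(u)=h_{t_u}(j_u)$.

The product of Alice's Kraus operators is $q^{-(N-1)/2}$ times the projector onto the span of the vectors $|u,a(u)\rangle$. Controlled on $u$, she now erases $\mathsf A_0$ and writes $b(u)$ and $z(u)$. Bob acts symmetrically.

On each side, the overall map is $|u\rangle\mapsto|u\rangle|\lambda(u)\rangle$, up to a scalar independent of $u$. So the answer test passes, and the swap test compares identical pure states. The verifier accepts with probability 1.

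## 7. Soundness

Fix any strategy. Its broadcasts form a finite tree. Give this tree the probabilities that arise when the verifier prepares the swap test.

At every node $v$, the state is a product between Alice's side and Bob's side, where each side includes the corresponding registers of the verifier. Imagine measuring $\Xi,\mathsf A,\Xi',\mathsf B'$, which commutes with everything the provers do. Define
$$\alpha^t_v(j,a)=\frac{\Pr[u(\Xi)=(t,j),\ \mathsf A=a\mid v]}{\mu(t,j)},\qquad\beta^t_v(j,b)=\frac{\Pr[u(\Xi')=(t,j),\ \mathsf B'=b\mid v]}{\mu(t,j)}.$$
By the product structure, $(\alpha^t,\beta^{t'})$ is a bimartingale for all $t,t'$.

The next proposition holds whether or not $x\in L$.

**Proposition 9.** There is a constant $\varepsilon_0>0$ with the following property. If the strategy is accepted with probability at least $1-\varepsilon_0$, then one can assign a record $\sigma_\tau$ to each leaf $\tau$ so that, with probability at least $0.99$ over $\tau$ and a uniform $t\in[N]$:

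- $\sigma_\tau$ is valid;
- $\alpha^t$ publishes $\Gamma(g_t)$ and $\beta^t$ publishes $\Gamma(h_t)$, where $g_t,h_t$ are the prefixes of $\sigma_\tau$.

Call such a pair $(\tau,t)$ *good*.

*Proof.* Write $\varepsilon=\varepsilon_0$ and $\eta=2\sqrt{8\varepsilon}$. Each of the two tests rejects with probability at most $2\varepsilon$.

Given $\tau$, the state entering the swap test is a product $\rho_\tau\otimes\rho'_\tau$. Let $p_\tau(u,\lambda)$ be the distribution of $(u(\Xi),\mathsf{ABZ})$ in $\rho_\tau$, and define $p'_\tau$ likewise. Measuring $\Xi$ and $\Xi'$ at the start gives the provers independent classical questions. So Bayes' rule gives, for every pair of classical questions,
$$\Pr[\tau,\lambda,\lambda'\mid u,u']=\Pr[\tau]\,\frac{p_\tau(u,\lambda)}{\mu(u)}\,\frac{p'_\tau(u',\lambda')}{\mu(u')}.\tag{5}$$

*Step 1: the two distributions are close.* The swap test gives $\mathbb E\operatorname{Tr}\rho_\tau\rho'_\tau\ge1-4\varepsilon$. We have $\operatorname{Tr}\rho\rho'\le\|\sqrt\rho\sqrt{\rho'}\|_1$, and fidelity does not decrease under measurement. Therefore
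$$\mathbb E_\tau\sum_{u,\lambda}\sqrt{p_\tau(u,\lambda)p'_\tau(u,\lambda)}\ge1-4\varepsilon.\tag{6}$$
Since $\|p-p'\|_1\le2\|\sqrt p-\sqrt{p'}\|_2$, it follows that $\mathbb E\|p_\tau-p'_\tau\|_1\le\eta$.

*Step 2: the transcript barely changes the question distribution.* Put $P=p_\tau(u)/\mu(u)$ and $P'=p'_\tau(u)/\mu(u)$, where $\tau$ and $u\sim\mu$ are independent. Clearly $\mathbb EP=\mathbb EP'=1$. Summing (5) with $u'=u$ gives $\mathbb EPP'=1$. By (6) and Cauchy–Schwarz, $\mathbb E\sqrt{PP'}\ge1-4\varepsilon$. Hence
$$\mathbb E(\sqrt P-\sqrt{P'})^2\le8\varepsilon,\qquad\mathbb E(\sqrt{PP'}-1)^2\le8\varepsilon,$$
and so
$$\mathbb E|P-1|\le\mathbb E\bigl[\sqrt P\,|\sqrt P-\sqrt{P'}|\bigr]+\mathbb E|\sqrt{PP'}-1|\le\eta.$$

Define the answer rule $c_\tau(\lambda\mid u)=p_\tau(u,\lambda)/p_\tau(u)$, arbitrarily when $p_\tau(u)=0$. Write $\mu c_\tau$ for the distribution $\mu(u)c_\tau(\lambda\mid u)$, and put
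$$e_\tau=\|p_\tau-\mu c_\tau\|_1+\|p'_\tau-\mu c_\tau\|_1.$$
The first term has mean $\mathbb E|P-1|\le\eta$. By Step 1, $\mathbb Ee_\tau\le3\eta$.

*Step 3: the rule passes the classical test.* Let $\gamma_\tau$ be the failure probability of $c_\tau$. In (5), lower each of the two ratios to its minimum with the corresponding value of $c_\tau$. Both questions have marginal $\mu$, so relative to two independent uses of $c_\tau$ this loses total mass at most $e_\tau$.

The answer test therefore rejects with probability at least $\mathbb E(\gamma_\tau-e_\tau)$. Thus
$$\mathbb E\gamma_\tau\le\bar\gamma:=2\varepsilon+3\eta.$$

*Step 4: decoding.* Except with probability $4Q\bar\gamma$, we have $\gamma_\tau<1/(4Q)$. In that case take $\sigma_\tau$ from Lemma 8. Otherwise choose it arbitrarily. In the first case,
$$\min\{1,\alpha^t_\tau(j,g_t(j))\}\ge c_\tau(a=g_t(j)\mid t,j)-\sum_\lambda\Bigl|\frac{p_\tau((t,j),\lambda)}{\mu(t,j)}-c_\tau(\lambda\mid t,j)\Bigr|.$$
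The same holds for Bob, with $\beta^t$, $b$, $h_t$ and $p'_\tau$.

Let $D_t=1-\frac1q\sum_j\min\{1,\alpha^t_\tau(j,g_t(j))\}$, and define $D'_t$ likewise for Bob. Averaging over positions and using $\mu(t,j)=1/(4Nq)$ gives
$$\mathbb E_t(D_t+D'_t)\le8\gamma_\tau+4\delta+4e_\tau.$$
Publication fails only if $D_t+D'_t>1/2$. So $(\tau,t)$ fails to be good with probability at most
$$4Q\bar\gamma+16\bar\gamma+8\delta+24\eta.$$
Since $8\delta=0.008$, this is at most $0.01$ for a small enough constant $\varepsilon$. ∎

**Proof of Theorem 1(b).** Let $L\in\mathsf{EXPSPACE}$. Then $\log N=\operatorname{poly}(|x|)$, so the verifier is efficient. Completeness was shown in Section 6.3.

Suppose $x\notin L$ and some strategy is accepted with probability at least $1-\varepsilon_0$. Fix $t$. For strings $g$ of the length of $g_t$, define
$$A_g=\Gamma(g),\qquad B_g=\bigcup_{r\in\mathrm{Bad}(g)}\Gamma((g,r)).$$
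Both families are sparse. Each member has at most $b_0q\le\kappa q^2$ points, and two members of one family with distinct indices meet in at most $b_0^2K\le\kappa q$ rows.

By (3), for each $t$ the probability that $\alpha^t$ publishes $A_g$ and $\beta^t$ publishes $B_g$ for a common $g$ is at most $0.02$.

On the other hand, by Proposition 9 and Lemma 7, with probability at least $0.49$ the pair $(\tau,t)$ is good and $r_t\in\mathrm{Bad}(g_t)$. In that case $A_{g_t}$ and $B_{g_t}\supseteq\Gamma(h_t)$ are both published. This is a contradiction. ∎

## 8. Completing the proofs

### 8.1 Amplification and prior entanglement

Repeat the protocol $w$ times in sequence, and accept if every run accepts. We must check that conditioning on acceptance cannot entangle the provers.

Suppose a run starts from a product state. Given the verifier's classical choices and the transcript, the state before the final measurement is a product between the two sides.

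Both accepting operators are separable across this cut. That of the answer test is diagonal. That of the swap test is the projector onto the symmetric subspace, which is proportional to $\int|\psi\rangle\langle\psi|\otimes|\psi\rangle\langle\psi|\,d\psi$. So after acceptance the provers hold a mixture of product states.

By induction, the soundness of $w$ runs is at most $(1-\varepsilon_0)^w$. Together with Theorem 1(a), this proves $\mathsf{QMIP}^{\rm LOCC}=\mathsf{EXPSPACE}$.

Any $E$-qubit state is at most $2^E$ times the maximally mixed state in the semidefinite order, and the latter is a product state. So with $E$ qubits of prior entanglement the soundness is at most $2^E(1-\varepsilon_0)^w$, and $w=O(E+1)$ suffices.

For the upper bound, enumerate a net of $E$-qubit states in exponential space. Apply Proposition 5 to the verifier that distributes the chosen state in an extra first round. This proves **Theorem 1(c)**. ∎

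### 8.2 Hardness in Theorem 3

Take $L$ to be PSPACE-complete, so that $N=\operatorname{poly}(|x|)$. The verifier's initial state, including its classical choices, and its accepting operator are then rational matrices of polynomial size, computable in polynomial time. This proves (a).

For (b), we make the replies classical by teleportation. Let each reply have dimension $D$. The verifier additionally sends each prover half of a $\Phi_D$ and receives a Pauli label. It applies that correction to its own half and treats the result as the reply.

The value is unchanged. Provers in the new game can teleport their old replies. Conversely, provers in the old game can simulate the extra pair and the correction locally.

Let $\omega$ be the new initial state, and let $\Pi_o$ be the accepting operator on the verifier's registers $V$ for the pair of labels $o$. Put
$$G_o=\operatorname{Tr}_V[(\Pi_o\otimes I)\omega]\succeq0,\qquad Z=\sum_o\operatorname{Tr}G_o\in(0,D^4].$$
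An LOCC measurement $\{M_o\}$ is accepted with probability $\sum_o\operatorname{Tr}M_oG_o$. This is $Z$ times its success probability on the ensemble with states $G_o/\operatorname{Tr}G_o$ and priors $\operatorname{Tr}G_o/Z$, omitting zero terms. Approximating the optimum within $\varepsilon_0/(3D^4)$ therefore decides $L$. ∎

### 8.3 Proof of Theorem 2(b)

Fix $L$ and $x\in L$, and let $N$ grow through powers of two. The honest strategy is an LOCC channel of local input dimension $d$, with $N\le d\le\operatorname{poly}(N)$. Suppose an $r$-broadcast channel is within diamond distance $\varepsilon_0$ of it. Then Proposition 9 applies to that channel.

For fixed $t<t'$, apply Lemma 6 twice.

- Take Bob's sparse family of graphs of all strings of the length of $h_t$. Pair each with the graph of its prefix of the length of $g_t$.
- Take Alice's sparse family of graphs of all strings of the length of $g_{t'}$. Pair each with the graph of its prefix of the length of $h_t$.

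Outside an event of probability $0.02$, whenever $(\tau,t)$ and $(\tau,t')$ are both good we get
$$T_{\alpha^t}(\Gamma(g_t))<T_{\beta^t}(\Gamma(h_t))<T_{\alpha^{t'}}(\Gamma(g_{t'})).\tag{7}$$

Let $n_\tau(t)$ be the index of the original broadcast that contains the time $T_{\alpha^t}(\Gamma(g_t))$, or $r+1$ if that time is infinite. The first time in (7) lies in a broadcast of Alice and the second in a broadcast of Bob. So (7) implies $n_\tau(t)<n_\tau(t')$.

Identify $[N]$ with binary strings in lexicographic order. Choose a uniform $i\in[\log_2N]$ and a uniform prefix of length $i-1$. Let $t$ and $t'$ be independent uniform extensions of this prefix whose $i$th bits are 0 and 1 respectively.

The average of the laws of $t$ and $t'$ is uniform, so both pairs are good with probability at least $0.98$. Hence
$$\Pr[n_\tau(t)<n_\tau(t')]\ge0.96.$$

Given $\tau$, $i$ and the prefix, let $\nu$ be the total variation distance between the laws of $n_\tau(t)$ and $n_\tau(t')$. The conditional probability that $n_\tau(t)<n_\tau(t')$ is at most $1/2+\nu$. Thus $\mathbb E\nu\ge0.46$.

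Now let $t$ be uniform. By Pinsker's inequality, given $\tau$ and the prefix, $n_\tau(t)$ carries at least $\nu^2/2$ nats of information about the $i$th bit of $t$. The chain rule gives
$$\ln(r+1)\ge I(n_\tau(t);t\mid\tau)\ge\frac{0.46^2}{2}\log_2N.$$
Therefore $r+1\ge N^{0.1}=d^{\Omega(1)}$. ∎

## 9. What remains open

Our one-round protocol has constant soundness close to 1, and we reduce the error by sequential repetition. We do not settle the question of [BHP] on parallel repetition for LOCC provers. The exponents in Theorem 2 have not been optimized.

## References

- [AH] R. Aumann, S. Hart. Bi-convexity and bi-martingales. *Israel J. Math.* 54, 1986.
- [BCWW] H. Buhrman, R. Cleve, J. Watrous, R. de Wolf. Quantum fingerprinting. *Phys. Rev. Lett.* 87, 2001.
- [Ben+] C. Bennett et al. Quantum nonlocality without entanglement. *Phys. Rev. A* 59, 1999.
- [BGHSV] E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Short PCPs verifiable in polylogarithmic time. CCC 2005.
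- [BHP] M. Ben-Or, A. Hassidim, H. Pilpel. Quantum multi prover interactive proofs with communicating provers. FOCS 2008. arXiv:0806.3982.
- [BS] M. Braverman, J. Schneider. Information complexity is computable. arXiv:1502.02971.
- [Can+] R. Canetti et al. Fiat–Shamir: from practice to theory. STOC 2019.
- [Chi] E. Chitambar. Local transformations requiring infinite rounds of classical communication. arXiv:1105.3451.
- [CLMOW] E. Chitambar, D. Leung, L. Mančinska, M. Ozols, A. Winter. Everything you always wanted to know about LOCC (but were afraid to ask). arXiv:1210.4583.
- [GW] G. Gutoski, J. Watrous. Toward a general theory of quantum games. STOC 2007.
- [HJW] L. Hughston, R. Jozsa, W. Wootters. A complete classification of quantum ensembles having a given density matrix. *Phys. Lett. A* 183, 1993.
- [KM] H. Kobayashi, K. Matsumoto. Quantum multi-prover interactive proof systems with limited prior entanglement. *J. Comput. Syst. Sci.* 66, 2003.
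- [Kry] N. Krylov. On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients. *Probab. Theory Relat. Fields* 117, 2000.
- [Leak] Multi-prover interactive proof systems with leakage. arXiv:2605.09872.
- [LFKN] C. Lund, L. Fortnow, H. Karloff, N. Nisan. Algebraic methods for interactive proof systems. *J. ACM* 39, 1992.
- [LWY] D. Leung, A. Winter, N. Yu. LOCC protocols with bounded width per round optimize convex functions. arXiv:1904.10985.
- [Mie] T. Mie. Short PCPPs verifiable in polylogarithmic time with O(1) queries. *Ann. Math. Artif. Intell.* 56, 2009.
- [Sha] A. Shamir. IP = PSPACE. *J. ACM* 39, 1992.
- [TV] L. Trevisan, S. Vadhan. Pseudorandomness and average-case complexity via uniform reductions. *Comput. Complexity* 16, 2007.
- [XD] Y. Xin, R. Duan. Local distinguishability of orthogonal 2⊗3 pure states. *Phys. Rev. A* 77, 2008.
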